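\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,itemsep=\smallskipamount}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Wt}{\tilde W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ind}{ind}

\title[Modular Harish-Chandra series]{Modular Harish-Chandra series of reductive $p$-adic groups and affine Hecke algebras}
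\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harish-Chandra theory classifies the irreducible modular representations of a finite reductive group in terms of cuspidal representations and finite Hecke algebras. We prove the corresponding theorem for every reductive $p$-adic group and every prime $\ell\ne p$. The irreducible representations in characteristic $\ell$ with a given inertial cuspidal support are in bijection with the simple modules of a twisted extended affine Hecke algebra. The cuspidal representation need not be supercuspidal or lift to characteristic zero.

The parameters are obtained by reducing a Plancherel measure modulo $\ell$. If the residue cardinality is $1$ modulo $\ell$, the algebra is a twisted group algebra. We also show that parabolic induction creates no constituent outside the series when the finite extended parahoric subalgebras are semisimple.
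\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Finite reductive groups}
Each irreducible complex representation of a finite reductive group embeds in the parabolic induction of a cuspidal representation $\sigma$. Howlett and Lehrer \cite{HL} proved that the endomorphism algebra of this induced representation is the Hecke algebra of a finite Coxeter group, extended by a twisted group algebra. Its simple modules index the irreducible constituents.

In a positive characteristic other than the defining one, the induced representation is in general neither semisimple nor projective, and $\sigma$ may have no lift to characteristic zero. Geck, Hiss and Malle \cite{GHM} showed that the classification survives. The irreducible subrepresentations correspond to the simple modules of an algebra of the same shape.

\subsection{Harish-Chandra series of $p$-adic groups}
Let $G$ be a connected reductive group over a nonarchimedean local field with residue cardinality $q$ and residue characteristic $p$. Let $k$ be algebraically closed of characteristic $\ell>0$, with $\ell\ne p$. Every irreducible smooth $k$-representation of $G$ embeds in $i_P\sigma$ for a parabolic subgroup $P=MN$ and an irreducible cuspidal representation $\sigma$ of $M$. The pair $(M,\sigma)$ is unique up to conjugacy \cite[II.2]{Vig1}. Its class $\fs$ up to conjugacy and unramified twist determines the \emph{Harish-Chandra series} $\Irr(G)_\fs$, and these series partition $\Irr(G)$.

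Over $\mathbb C$, the series are the Bernstein components. They have been related to affine Hecke algebras through types \cite{Mor,AFMO}, and through intertwining operators by Heiermann \cite{Hei} and Solleveld \cite{Sol1}. In characteristic $\ell$, the series were described for $\mathrm{GL}_n$ and its inner forms by Vign\'eras \cite{Vig2} and M\'inguez--S\'echerre \cite{MS}, using types. For the Hecke algebras of types of tame groups, see \cite{AFMO,DF}. To our knowledge, no description of the modular series was known for general $G$.

He \cite{He} determined the kernel of the trace map both for $G$ and for affine Hecke algebras over $k$. From this he deduced a formula for the number of rigid representations of an affine Hecke algebra at arbitrary parameters. The present paper links these two settings: the classification of $\Irr(G)$ reduces to cuspidal representations and to affine Hecke algebras over $k$.

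\subsection{Main results}
Let $M^0$ be the subgroup of $M$ generated by its compact subgroups, and let $\sigma_0$ be an irreducible constituent of $\sigma|_{M^0}$. Put
\[
 \Pi=i_P\bigl(\ind_{M^0}^M\sigma_0\bigr),\qquad
 \cH_\fs=\End_G(\Pi),\qquad
 \Wt=\operatorname{Stab}_{N_G(M)}(\sigma_0)/M^0 .
\]

\begin{theoremintro}[Theorem~\ref{thm:algebra}]
There is a decomposition $\Wt=W_a\rtimes\Omega$, with $W_a$ an affine Weyl group, such that
\[
 \cH_\fs\cong\cH(W_a,\mathbf q)\rtimes k[\Omega,\mu].
\]
Here $\mathbf q=(q_s)$ is an $\Omega$-invariant family of parameters in $k\setminus\{0,1\}$, and $\mu$ is a $2$-cocycle with values in $k^\times$.
\end{theoremintro}

The representation $\Pi$ need not be projective, and it may have irreducible subquotients in other series. It still classifies its own series.

\begin{theoremintro}[Theorem~\ref{thm:classification}]
The functor $\cF=\Hom_G(\Pi,-)$ gives a bijection from $\Irr(G)_\fs$ to the set of isomorphism classes of simple right $\cH_\fs$-modules. If $\pi\in\Irr(G)_\fs$ and $V=i_P(\sigma\otimes\chi)$ with $\chi$ unramified, then $[V:\pi]=[\cF V:\cF\pi]$.
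\end{theoremintro}

There is no restriction on $G$, on the local field, or on $\ell\ne p$.

The proofs follow the method of intertwining operators of \cite{Hei,Sol1}, and the shape of the answer is the one found in \cite{Mor,AFMO}. Over $\mathbb C$ this method rests on projectivity and unitarity, and we need a replacement for each. First, the Jacquet modules of $\Pi$ are semisimple over $M^0$ (Proposition~\ref{prop:semisimple}). This bounds the poles of the intertwining operators, and makes $\Pi$ quasi-projective in the sense used in \cite{GHM,Vig2}. Second, the $j$-function of $\sigma$ is finite and nonzero at infinity (Theorem~\ref{thm:j}). This forces a quadratic relation with an invertible parameter. Both the classification and this second point use the finiteness theorems of Dat--Helm--Kurinczuk--Moss \cite{DHKM}.

\subsection{The parameters}
Each parameter comes from a Levi subgroup in which $M$ is maximal.

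\begin{theoremintro}[Theorem~\ref{thm:j}, \eqref{eq:j} and Theorem~\ref{thm:q1}]
\leavevmode
\begin{enumerate}
\item Let $\tau$ be any absolutely irreducible representation of $M$ in characteristic zero whose reduction contains $\sigma$. Such a $\tau$ exists. The rank-one $j$-functions of $\sigma$ are the reductions of those of $\tau$, and they determine the parameters in each root direction up to inversion.
\item If $q\equiv1\pmod\ell$, then $W_a=1$. Thus $\cH_\fs$ is a twisted group algebra of $\Wt$.
\end{enumerate}
\end{theoremintro}

Part (2) always applies when $\ell=2$. It parametrizes $\Irr(G)$ by cuspidal pairs together with irreducible projective representations of their stabilizers; see Corollary~\ref{cor:q1}.

\subsection{Constituents outside the series}
Let $\cC_\fs$ be the category of subquotients of direct sums of copies of $\Pi$.

\begin{theoremintro}[Theorem~\ref{thm:closed}]
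Suppose that $\Omega$ has no element of order $\ell$ and that the finite parahoric subalgebras of $\cH(W_a,\mathbf q)$ are semisimple. Then $\cF$ is an equivalence from $\cC_\fs$ to the category of right $\cH_\fs$-modules. In particular, all irreducible subquotients of $i_P(\sigma\otimes\chi)$ lie in $\Irr(G)_\fs$.
\end{theoremintro}

For the affine Hecke algebras of \cite{He}, this hypothesis is equivalent to injectivity of the trace map on the compact cocenter \cite[Proposition~4.1]{He}. So, for these algebras, a constituent outside the series forces a nonzero kernel. We do not prove the converse.

As a consequence, if $q\equiv1\pmod\ell$ and $\ell$ does not divide the order of the relative Weyl group $W_0$, then every irreducible cuspidal representation of $G$ is supercuspidal. For $\mathrm{GL}_n$ this is the quasi-banal case treated by Vign\'eras in the appendix to \cite{CHT}.

\section{Preliminaries}

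\subsection{Notation}
Let $F$ be the local field and $\varpi$ a uniformizer. Fix $p^{1/2}\in k$, and use it to normalize parabolic induction $i_P$ and Jacquet restriction $r_P$. All representations are smooth.

Fix a Levi subgroup $M$, with maximal split central torus $A_M$. Let $\cP(M)$ be the set of parabolic subgroups $Q=MN_Q$, and write $\bar Q$ for the opposite of $Q$. Let $\Phi$ be the set of indivisible roots of $A_M$, and $\Phi(Q)$ the set of those in $N_Q$. The walls $\ker\alpha$ cut $\mathfrak a=X_*(A_M)\otimes\mathbb R$ into chambers indexed by $\cP(M)$. Each $\alpha\in\Phi$ gives a Levi subgroup $L_\alpha$ with opposite maximal parabolic subgroups $P_{\pm\alpha}=MN_{\pm\alpha}$.

The valuation embeds $M/M^0$ as a lattice in $\mathfrak a$. The finite group $W(M)=N_G(M)/M$ acts faithfully on $\mathfrak a$. Hence the action of $M/M^0$ by translations extends to a faithful action of $N_G(M)/M^0$ by isometries of an affine space $\mathfrak A$ under $\mathfrak a$.

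\begin{theorem}[{\cite[Theorems~1.1, 1.2, Corollaries~1.3, 1.5]{DHKM}}]\label{thm:dhkm}
Let $R$ be a noetherian $\ZZ[p^{-1/2}]$-algebra.
\begin{enumerate}
\item Over $R$, the functor $r_{\bar Q}$ is right adjoint to $i_Q$, and it preserves admissibility.
\item Suppose that $R$ is a $\ZZ_\ell$-algebra. Then the Hecke algebra of each open compact subgroup is finite over its center, which is finitely generated over $R$. Every finitely generated representation is admissible over the Bernstein center.
\end{enumerate}
\end{theorem}

\subsection{The induced family}
Fix $\sigma$ and $\sigma_0$ as in the introduction. The restriction $\sigma|_{M^0}$ is semisimple of finite length. The irreducible representations of $M$ containing $\sigma_0$ are the unramified twists of $\sigma$. Let $N_\sigma\subseteq N_G(M)$ be the stabilizer of the isomorphism class of $\sigma_0$, and put
\[
 \Wt=N_\sigma/M^0,\qquad \Lambda=(N_\sigma\cap M)/M^0,\qquad W=\Wt/\Lambda\subseteq W(M).
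\]

Consider the pairs $(n,\eta)\in N_\sigma\times\mathrm{GL}(\sigma_0)$ with $\eta\sigma_0(m)\eta^{-1}=\sigma_0(nmn^{-1})$ for all $m\in M^0$. Modulo the pairs $(m,\sigma_0(m))$, they form a central extension $\hat W$ of $\Wt$ by $k^\times$. For a subgroup $\Gamma\subseteq\Wt$, let $\hat\Gamma$ be its preimage. We write $k[\hat\Gamma]$ for the twisted group algebra, in which the central $k^\times$ is identified with the scalars.

Put $\Sigma=\ind_{M^0}^M\sigma_0=k[M]\otimes_{k[M^0]}\sigma_0$. An element $(n,\eta)\in\hat\Lambda$ acts on $\Sigma$ by $m\otimes x\mapsto mn^{-1}\otimes\eta x$. By Frobenius reciprocity, this identifies $B=k[\hat\Lambda]$ with $\End_M(\Sigma)$. The ring $B$ is a domain, and $\Sigma$ is free over it.

The lattice $A=\{y(\varpi):y\in X_*(A_M)\}$ is central in $M$. Its action on $\Sigma$ embeds $k[A]$ in the center of $B$, and $B$ is finite free over $k[A]$. Put $\KK=\Frac k[A]$, and use a subscript $\KK$ for $-\otimes_{k[A]}\KK$. Then $D=B_\KK=\End_M(\Sigma_\KK)$ is a division algebra. For $Q\in\cP(M)$, put $\Pi_Q=i_Q\Sigma\subseteq\Pi_{Q,\KK}$. An operator between the spaces $\Pi_{Q,\KK}$ is \emph{integral} if it preserves the subspaces $\Pi_Q$.

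\begin{proposition}\label{prop:semisimple}
For $P,Q\in\cP(M)$, the restriction of $r_Q\Pi_P$ to $M^0$ is semisimple.
\end{proposition}

\begin{proof}
Since $\Sigma$ is cuspidal, the geometric lemma \cite[II.2]{Vig1} filters $r_Q\Pi_P$ by the conjugates ${}^w\Sigma$, $w\in W(M)$. These are free over $k[A]$, so $r_Q\Pi_P$ embeds in $r_Q\Pi_{P,\KK}$. The central subgroup $A\subseteq M$ acts on ${}^w\Sigma_\KK$ by the character $a\mapsto w^{-1}(a)\in\KK^\times$. These characters are distinct, so $r_Q\Pi_{P,\KK}=\bigoplus_w{}^w\Sigma_\KK$. This is semisimple over $M^0$, and so is every subrepresentation.
\end{proof}

\subsection{Intertwining operators}
Choose Haar measures on the groups $N_\alpha$ for which open compact subgroups have volume in $p^\ZZ$. Use the product measures on the groups $N_Q\cap N_{Q'}$. For $n\in N_G(M)$, let $\delta_\alpha(n)$ be the factor by which conjugation $N_\alpha\to N_{n\alpha}$ multiplies volumes. We may assume that $\delta_\alpha\delta_{-\alpha}=1$. Indeed, the stabilizer of $\{\pm\alpha\}$ preserves the measure on $N_\alpha\times N_{-\alpha}$, since $M$ does and has finite index in it. So we can transport this measure along each orbit.

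Let $R$ be a $\ZZ[p^{-1/2}]$-algebra and $\tau$ an $R[M]$-module. Let $(i_P\tau)^\circ$ consist of the functions whose support avoids $\overline{PQ}\setminus PQ$. For such a function $\phi$, the integral
\begin{equation}\label{eq:integral}
 \int_{N_Q\cap N_{\bar P}}\phi(u)\,du
\end{equation}
is a finite sum. It defines an $M$-map $r_Q(i_P\tau)^\circ\to\tau$. Call $\tau$ \emph{regular} if, for all $P$ and $Q$, some element of $R[A]$ acts as $1$ on $\tau$ and as $0$ on $r_Q(i_P\tau/(i_P\tau)^\circ)$. The map then extends uniquely to $r_Qi_P\tau$. Frobenius reciprocity gives
\[
 J_{Q|P}:i_P\tau\longrightarrow i_Q\tau,
\]
with $(J_{Q|P}\phi)(1)$ equal to \eqref{eq:integral} on $(i_P\tau)^\circ$. This is the construction of \cite[IV.1]{Wal} and \cite{Dat}; see also \cite{MT} and \cite[Appendix~B]{DHKM2}. It is functorial in $R$ and $\tau$. For regular representations of finite length over a field, these references also give:
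\begin{enumerate}[label=(J\arabic*)]
\item If $P$ and $Q$ lie in a parabolic subgroup with Levi factor $L\supseteq M$, then $J_{Q|P}$ is induced from $J_{Q\cap L|P\cap L}$.
\item If no wall separates $Q$ from both $P$ and $Q'$, then $J_{Q'|Q}J_{Q|P}=J_{Q'|P}$.
\end{enumerate}
The $\KK[M]$-module $\Sigma_\KK$ is regular, and its operators $J_{Q|P}$ are $D$-linear.

For $\hat w=(n,\eta)\in\hat W$, put $a_{\hat w}(m\otimes x)=nmn^{-1}\otimes\eta x$. Define an isomorphism $\lambda(\hat w):\Pi_P\to\Pi_{wP}$ by
\[
 (\lambda(\hat w)\phi)(g)=\prod_{\alpha\in\Phi(P)}\delta_\alpha(n)^{1/2}\cdot a_{\hat w}\,\phi(n^{-1}g).
\]
Then $\lambda$ is multiplicative, and on $\hat\Lambda$ it agrees with the action of $B$. It extends to $\Pi_{P,\KK}$. For $\hat w$ represented in a Levi subgroup $L$ as in (J1), it is induced from the corresponding operator for $L$. A change of variables in \eqref{eq:integral}, using $\delta_\alpha\delta_{-\alpha}=1$, gives
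\begin{equation}\label{eq:equivariance}
 \lambda(\hat w)J_{Q|P}=J_{wQ|wP}\lambda(\hat w).
\end{equation}

\section{The \texorpdfstring{$j$}{j}-function in characteristic \texorpdfstring{$\ell$}{l}}

\subsection{Statement}
In this section, $M$ is a maximal proper Levi subgroup of a reductive group $L$, and $P\in\cP(M)$. Let $\xi:M/M^0\to\ZZ$ be a nonzero homomorphism that is trivial on $A_L$. For a representation $\tau$ of $M$, put $\tau_t=\tau\otimes t^\xi$, where $t$ is an indeterminate.

Let $\tau$ be admissible and absolutely irreducible over a field $E$, and let $1\ne a\in A\cap L^0$. In the geometric lemma for $\tau_t$, the piece indexed by $w$ has $a$-eigenvalues of the form $c\,t^{\xi(w^{-1}a)}$. Now $\xi$ is proportional to the inner product with $a$. Hence $\xi(w^{-1}a)\ne\xi(a)$ unless the piece is $\tau_t$ itself. It follows that $\tau_t$ is regular over $E(t)$, and that $J_{P|\bar P}J_{\bar P|P}$ is a scalar $j_\tau(t)\in E(t)$. This scalar is unchanged when $P$ and $\bar P$ are interchanged. Up to a constant, it is the inverse of Harish-Chandra's $\mu$-function.

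\begin{theorem}\label{thm:j}
Let $\sigma$ be an irreducible cuspidal $k$-representation of $M$.
\begin{enumerate}
\item There are a finite extension $\cO$ of the Witt ring of $k$ and an absolutely irreducible representation $\tau$ over $\Frac\cO$ with an admissible $\cO$-lattice whose reduction has $\sigma$ as a subquotient. For every such $\tau$, the function $j_\sigma$ is the reduction of $j_\tau$.
\item The function $j_\sigma$ has neither a zero nor a pole at $t=0$ or $t=\infty$.
\end{enumerate}
\end{theorem}

We use two facts in characteristic zero. They hold over $\mathbb C$, and hence over any algebraically closed field of characteristic zero, since an irreducible representation descends to a countable subfield.
\begin{enumerate}[label=(H\arabic*)]
\item Let $(M',\rho)$ be the cuspidal support of $\tau$. Then $j_\tau(t)$ is a nonzero constant times $\prod_\beta j_\beta(\rho\otimes t^\xi)$. Here $\beta$ runs over the indivisible roots of $A_{M'}$ in $N_P$, and $j_\beta$ is the $j$-function for $M'\subset L_\beta$ \cite[IV.3]{Wal}.
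\item Each factor is a nonzero constant, or a nonzero constant times
\[
 \frac{(1-bx)(1-bx^{-1})(1+b'x)(1+b'x^{-1})}{(1-x^2)(1-x^{-2})},
\]
where $bb'\ne0$ and $x$ is a nonconstant monomial in $t$. This is Silberger's formula \cite{Sil}; see \cite[\S1]{Hei} and \cite[\S1]{Sol2}.
\end{enumerate}

\subsection{A nonvanishing lemma}
The following argument adapts Dat's proof of generic irreducibility by valuations \cite{Dat}.

\begin{lemma}\label{lem:valuation}
Let $R$ be a discrete valuation ring containing $p^{-1/2}$. Let $\rho$ be an admissible, absolutely irreducible, cuspidal representation of $M$ over $\Frac R$, with central character $\omega$. If $\omega(A\cap L^0)\not\subseteq R^\times$, then $\rho$ is regular and $J_{P|\bar P}J_{\bar P|P}\ne0$.
\end{lemma}

\begin{proof}
Let $v$ be the valuation. After extending $R$ and twisting by an unramified character of $L$, we may assume that $v\circ\omega$ vanishes on $A_L$. If $W(M)$ has a nontrivial element $s$, then $v\circ{}^s\omega=-v\circ\omega\ne v\circ\omega$. So $\rho$ is regular. Choose $P$ so that $v\circ\omega$ is positive on the elements of $A$ that strictly contract $N_P$.

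Let $V=\ker J_{\bar P|P}$. The $\omega$-eigenspace of $r_{\bar P}i_P\rho$ is $\rho$, and \eqref{eq:integral} is injective on it. Hence the only possible exponent of $r_{\bar P}V$ is ${}^s\omega$. The only possible exponent of $r_PV$ is $\omega$: this follows by conjugation if $s$ exists, and from the geometric lemma otherwise. The Jacquet modules for the other classes of proper parabolic subgroups vanish.

Let $A^+$ be the finitely generated monoid of dominant cocharacters of a maximal split torus, evaluated at $\varpi$. Let $U$ be a small open pro-$p$ subgroup with Iwahori factorizations, and $e_U$ its idempotent. The map $a\mapsto e_Uae_U$ is multiplicative on $A^+$. The nonzero eigenvalues of $e_Uae_U$ on $V^U$ are eigenvalues of $a$ on the coinvariants of the unipotent radical contracted by $a$ \cite[II.3]{Vig1}. By the previous paragraph, they lie in $R$. These operators therefore span a finite $R$-module.

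By the Cartan decomposition, $L=C_1A^+C_2$ with $C_1$ and $C_2$ compact. Fix $x\in V$ and an open pro-$p$ subgroup $U'$. For small $U$ and all $c_i\in C_i$,
\[
 e_{U'}c_1ac_2x=(e_{U'}c_1)(e_Uae_U)(c_2x).
\]
The outer factors take finitely many values. Hence $R[L]x$ is admissible over $R$. By Theorem~\ref{thm:dhkm}(1), so is its Jacquet module. Thus every exponent of $V$ takes values in $R^\times$. If $V\ne0$, then $\omega$ is an exponent by Frobenius reciprocity, a contradiction.

So $J_{\bar P|P}$ is injective. It identifies the $\omega$-eigenspaces of $r_Pi_P\rho$ and $r_Pi_{\bar P}\rho$, both of which are $\rho$. Since $J_{P|\bar P}$ is nonzero on the latter, the composite is nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:j}}
The existence of $\tau$ is known (compare \cite{Dat,DHKM2}), and we recall a proof. Let $\cO$ be a finite extension of the Witt ring containing a lift of $p^{1/2}$. Choose an open pro-$p$ subgroup $U\subset M$ with $\sigma^U\ne0$. Let $H$ be its Hecke algebra over $\cO$, and $Z$ the center of $H$. Complete $H$ at the maximal ideal of $Z$ that kills $\sigma^U$. By Theorem~\ref{thm:dhkm}(2), the completion $\hat H$ is flat over $\cO$ and finite over the complete local ring $\hat Z$. So $\sigma^U$ has a projective cover $Y$, and $Y[1/\ell]\ne0$.

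The residue fields of $\hat Z[1/\ell]$ at maximal ideals are finite over $\Frac\cO$. Hence $Y[1/\ell]$ has a finite-dimensional simple quotient. It is $\tau^U$ for an irreducible representation $\tau$. The image $Y_0$ of $Y$ in $\tau^U$ is an $\cO$-lattice with quotient $\sigma^U$. The Bernstein center acts on $\tau_\cO=\cO[M]Y_0$ through a subalgebra of $\End_\cO(Y_0)$, so $\tau_\cO$ is admissible by Theorem~\ref{thm:dhkm}(2). Its reduction has $\sigma$ as a subquotient. After enlarging $\cO$ and passing to a constituent, $\tau$ is absolutely irreducible.

Now let $\tau$ be as in (1); we enlarge $\cO$ when necessary. By Theorem~\ref{thm:dhkm}(1), all exponents of $\tau$ are units. Let $R$ be the localization of $\cO[t]$ at the prime generated by a uniformizer of $\cO$. The difference $ct^m-c't^{m'}$ is a unit of $R$ when $c,c'\in\cO^\times$ and $m\ne m'$. Hence $(\tau_\cO\otimes R)\otimes t^\xi$ is regular over $R$. By functoriality, $j_\tau$ lies in $R$ and reduces to $j_\sigma$. This proves (1).

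Apply (H1). The central character of $\rho$ takes unit values. Let $t_0\ne0$ be algebraic over $\Frac\cO$ and not a unit. Since $\xi$ is nonzero on the coroot of each $\beta$, Lemma~\ref{lem:valuation} applies to $\rho\otimes t_0^\xi$ in $L_\beta$. So no factor has a zero or a pole at $t_0$. Together with (H2), this gives
\[
 j_\tau(t)=c\prod_{i=1}^r\frac{t-a_i}{t-b_i},\qquad a_i,b_i\in\cO^\times .
\]
Lemma~\ref{lem:valuation}, applied to $\sigma_t$ over $k[t]_{(t)}$, shows that $j_\sigma\ne0$. Hence $c$ is a unit. Reducing the displayed formula proves (2). \qed

\section{The endomorphism algebra}

Fix $P\in\cP(M)$, and put $\Pi=\Pi_P$ and $\cH_\fs=\End_G(\Pi)$. For an affine Weyl group $W_a$, the algebra $\cH(W_a,\mathbf q)$ has generators $T_s$ subject to the braid relations and to $(T_s-q_s)(T_s+1)=0$. We rescale them so that $(T_s-v_s)(T_s+v_s^{-1})=0$, where $v_s^2=q_s$.

\begin{theorem}\label{thm:algebra}
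There are a normal affine reflection subgroup $W_a\subseteq\Wt$ and a $\Wt$-invariant family of parameters $q_s\in k\setminus\{0,1\}$ such that
\[
 \cH_\fs\cong\cH(W_a,\mathbf q)\rtimes k[\hat\Omega],
\]
where $\Omega\subseteq\Wt$ is the stabilizer of an alcove. Moreover, $\cH_\fs$ is free as a left $B$-module, and $\Pi_Q\cong\Pi$ for all $Q\in\cP(M)$.
\end{theorem}

\subsection{Rank one}
Fix $\alpha\in\Phi$ and put $L=L_\alpha$. Let $\Wt_\alpha=(N_\sigma\cap L^0)/M^0$ and $\Lambda_\alpha=\Lambda\cap\Wt_\alpha\cong\ZZ$. Choose $X\in\hat\Lambda_\alpha$ lifting the generator on which $\alpha$ is positive.

The elements of $\Wt_\alpha\setminus\Lambda_\alpha$, if there are any, invert $\Lambda_\alpha$. They are therefore involutions, and they act on $\mathfrak A$ as reflections. We call them \emph{$\alpha$-reflections}. Each has a lift $\hat s$ with $\hat s^2=1$, unique up to sign, and we only use such lifts. We scale $X$ so that $\hat sX\hat s=X^{-1}$. This condition does not depend on $\hat s$, and it determines $X$ up to sign.

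Write $\Pi_\pm=i^L_{P_{\pm\alpha}}\Sigma$ and $J_\pm=J_{P_{\pm\alpha}|P_{\mp\alpha}}$.

\begin{proposition}\label{prop:rankone}
Both $J_+J_-$ and $J_-J_+$ are given by one element $j_\alpha\in k(X)$, which is central in $D$. There is $\kappa_\alpha\in k^\times$ with the following properties.
\begin{enumerate}
\item If there is no $\alpha$-reflection, then $J_\pm$ are integral and $j_\alpha=\kappa_\alpha$.
\item If $\hat s$ lifts an $\alpha$-reflection, there are unique $\epsilon,\epsilon'\in k$ such that
\[
 J_+\lambda(\hat s)+f(X),\qquad f(X)=\frac{\epsilon+\epsilon'X^{-1}}{1-X^{-2}},
\]
is integral. We have $j_\alpha=\kappa_\alpha+f(X)f(X^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\KK_\alpha=\Frac k[A\cap L^0]$ and $\Sigma_\alpha=\Sigma\otimes_{k[A\cap L^0]}\KK_\alpha$. This module is already regular for $L$. Grade $\Sigma$ and $\Sigma_\alpha$ by $L/L^0$, giving $m\otimes x$ the degree of $m$. A function $\phi$ in an induced representation has degree $\gamma$ if $\phi(g)$ has degree $g\gamma$ for all $g$. The operators $J_\pm$ have degree zero. The degree zero part of $\End_M(\Sigma_\alpha)$ is $k(X)$.

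By the geometric lemma, each $\KK_\alpha$-linear endomorphism of $i_{P_\alpha}^L\Sigma_\alpha$ comes from $\End_M(\Sigma_\alpha)$. Hence $J_+J_-=j_\alpha\in k(X)$. It is central because $J_\pm$ are $D$-linear. Computing $J_-J_+J_-$ in two ways gives $J_-J_+=j_\alpha$.

Choose the embedding $\sigma_0\to\sigma$ to be an eigenvector for $X$ in $\Hom_{M^0}(\sigma_0,\sigma)$. The map $\Sigma\to\sigma_t$, $m\otimes x\mapsto t^{\xi(m)}\sigma(m)x$, then carries $X$ to a nonconstant monomial $ct^e$. By functoriality,
\begin{equation}\label{eq:specialize}
 j_\sigma(t)=j_\alpha(ct^e).
\end{equation}
By Theorem~\ref{thm:j}, $j_\alpha$ is finite and nonzero at $0$ and $\infty$.

The functions supported on the open cell give a subrepresentation $\Sigma\subseteq r_{P_\alpha}\Pi_-$. The quotient is ${}^n\Sigma$ if some $n\in N_L(M)\setminus M$ exists, and is zero otherwise. By Proposition~\ref{prop:semisimple}, this extension splits over $M^0$. Since ${}^n\Sigma$ is compactly induced from $M^0$, it splits over $M$. So \eqref{eq:integral} extends to an $M$-map $r_{P_\alpha}\Pi_-\to\Sigma$, which gives an $L$-map $J':\Pi_-\to\Pi_+$.

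The difference $J'-J_+$ corresponds to a map ${}^n\Sigma\to\Sigma_\alpha$. It is therefore zero, or of the form $d\lambda(\hat w)$, where $d\in\End_M(\Sigma_\alpha)$ and $\hat w\notin\hat\Lambda$ is represented in $L$. Take components of degree zero. In case (1), we find that $J_+$ is integral, and likewise $J_-$. Then $j_\alpha$ is a Laurent polynomial that is finite and nonzero at $0$ and $\infty$, so it is a nonzero constant.

In case (2), we find $f\in k(X)$ such that $T=J_+\lambda(\hat s)+f$ is integral. The integral elements of $k(X)$ are the Laurent polynomials, so $f$ is unique modulo $k[X^{\pm1}]$. The operator $TX-X^{-1}T=(X-X^{-1})f$ is integral. Hence $f$ has a unique representative of the stated form. For it, $f(X)+f(X^{-1})=\epsilon$. By \eqref{eq:equivariance}, $(J_+\lambda(\hat s))^2=j_\alpha$, and so
\[
 T^2-\epsilon T=j_\alpha-f(X)f(X^{-1}).
\]
The left side is integral, and the right side is finite at $0$ and $\infty$. It is therefore a constant. As $f(0)=0$, this constant is $j_\alpha(0)\ne0$.
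\end{proof}

\subsection{The affine Weyl group}
By (J1) and \eqref{eq:equivariance}, $\kappa_\alpha=\kappa_{\pm w\alpha}$ for $w\in W$. Multiply the measure on $N_\alpha$ by $\kappa_\alpha^{-1/2}$, using one square root for all $\pm w\alpha$. Then (J1), (J2) and \eqref{eq:equivariance} still hold, and now $\kappa_\alpha=1$. In case (2),
\begin{equation}\label{eq:j}
 j_\alpha=1+\frac{\epsilon^2+\epsilon'^2+\epsilon\epsilon'(X+X^{-1})}{(1-X^2)(1-X^{-2})}.
\end{equation}

Write $\epsilon=\epsilon(\hat s)$. Multiplying $f$ by $-1$ or by $X$ gives $\epsilon(-\hat s)=-\epsilon(\hat s)$ and $\epsilon(X\hat s)=\epsilon'$. Suppose that $\alpha\in\Phi(Q)$ and that $\ker\alpha$ is a wall of the chamber of $Q$. By (J1), $f$ is also characterized by the integrality of $J_{Q|sQ}\lambda(\hat s)+f$. Conjugating this operator by $\lambda(\hat w)$ shows that
\begin{equation}\label{eq:eps}
 \epsilon(\hat w\hat s\hat w^{-1})=\epsilon(\hat s)\qquad(\hat w\in\hat W).
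\end{equation}
The case $\hat w=\hat s$ shows that $\epsilon(\hat s)$ is the same for $\alpha$ and $-\alpha$.

Call $s$ \emph{relevant} if $\epsilon(\hat s)\ne0$. Let $W_a$ be generated by the relevant reflections, and let $\Phi_a$ be the set of $\alpha$ for which some $\alpha$-reflection is relevant. The relevant hyperplanes form a locally finite $\Wt$-stable arrangement, with infinitely many hyperplanes in each direction that occurs. Hence $W_a$ is an affine Weyl group, normal in $\Wt$, and its reflections are exactly the relevant ones \cite[V.3, VI.2]{Bou}.

Fix representatives for $k^\times/\{\pm1\}$. For relevant $s$, choose the lift $\hat s$ for which $\epsilon(\hat s)$ is one of them. Write
\[
 \epsilon(\hat s)=v_s-v_s^{-1},\qquad q_s=v_s^2\ne1,
\]
with $v_s$ depending only on the value $\epsilon(\hat s)$. Since $\epsilon(\hat s)^2=q_s-2+q_s^{-1}$, formulas \eqref{eq:specialize} and \eqref{eq:j} determine the parameters from $j_\sigma$, up to order and inversion.

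By \eqref{eq:eps}, conjugation by $\hat W$ permutes the chosen lifts. Each Coxeter relation $(ss')^m=1$ can be written as $us_1u^{-1}=s_2$, where $u$ is a word in $s,s'$ and $s_1,s_2\in\{s,s'\}$. So the chosen lifts satisfy the Coxeter relations. They identify $W_a$ with a normal subgroup of $\hat W$, and $\hat W=W_a\rtimes\hat\Omega$. In particular, the translation lattice $Q^\vee$ of $W_a$ is central in $\hat\Lambda$.

Let $\alpha\in\Phi_a$. The relevant $\alpha$-hyperplanes are equally spaced, and their labels $v_s$ alternate between two values $v_\alpha,v'_\alpha$, which may be equal. Fix a total order on $k$, and let $v_\alpha$ be the larger value. Let $Y_\alpha\in Q^\vee$ be the product of two consecutive reflections on which $\alpha$ is positive. Put
\[
 f_\alpha=\frac{(v_\alpha-v_\alpha^{-1})+(v'_\alpha-v_\alpha'^{-1})Y_\alpha^{-1}}{1-Y_\alpha^{-2}},
 \qquad c_\alpha=v_\alpha-f_\alpha\ne0 .
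\]
If all $\alpha$-reflections are relevant, we can choose the sign of $X$ so that $Y_\alpha=X$. Otherwise $Y_\alpha=X^2$ and $v_\alpha=v'_\alpha$. In both cases $f_\alpha$ is the function $f$ attached to a reflection with label $v_\alpha$. Put $c_\alpha=1$ for $\alpha\notin\Phi_a$. For all $\alpha\in\Phi$, the element $c_\alpha$ is central in $D$, and
\begin{equation}\label{eq:c}
 c_\alpha c_{-\alpha}=j_\alpha,\qquad \hat wc_\alpha\hat w^{-1}=c_{w\alpha}.
\end{equation}

If $Q$ and $Q'$ are adjacent across $\ker\alpha$ and $\alpha\notin\Phi_a$, then $J_{Q'|Q}$ and $J_{Q|Q'}$ are integral and mutually inverse. If $\alpha\in\Phi_a$, then $\lambda(\hat s)$ maps $\Pi_Q$ onto $\Pi_{Q'}$. So all $\Pi_Q$ are isomorphic.

\subsection{A Bernstein presentation}
Put $\Phi_a^+=\Phi_a\cap\Phi(P)$. For each simple root $\alpha$ of $\Phi_a^+$, choose a relevant $\alpha$-reflection $s_\alpha$ with label $v_\alpha$. These reflections fix a common point $x_0$ and generate a finite group $W_f$. By conjugation, $x_0$ lies on a hyperplane with label $v_\alpha$ for every $\alpha\in\Phi_a$. Take the alcove at $x_0$ in the positive chamber. Let $\Gamma\subseteq\Wt$ be the stabilizer of $\Phi_a^+$. Then $\Lambda\subseteq\Gamma$, and each element of $\Wt$ is uniquely a product $\gamma w$ with $\gamma\in\Gamma$ and $w\in W_f$.

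In the algebra $\mathcal A=\KK\otimes_{k[A]}k[\hat W]=\bigoplus_{w\in W}D\hat w$, put
\[
 T_{s_\alpha}=f_\alpha+c_\alpha s_\alpha\qquad(\alpha\text{ simple}).
\]

\begin{lemma}\label{lem:bernstein}
These elements satisfy the braid relations, and so define elements $T_w$ for $w\in W_f$. The space $\cH'=\bigoplus_{w\in W_f}k[\hat\Gamma]T_w$ is a subalgebra of $\mathcal A$ isomorphic to $\cH(W_a,\mathbf q)\rtimes k[\hat\Omega]$.
\end{lemma}

\begin{proof}
Let $\mathfrak A'$ be the quotient of $\mathfrak A$ by the common kernel of $\Phi_a$. Let $W_e$ be the group of isometries of $\mathfrak A'$ that preserve the labelled arrangement. For $g\in W_e$ and $\alpha\in\Phi_a$, the point $gx_0$ lies on an $\alpha$-hyperplane with label $v_\alpha$. So the translation from $x_0$ to $gx_0$ belongs to $W_e$. Thus $W_e=\mathbb X\rtimes(W_f\rtimes R)$, where $\mathbb X\supseteq Q^\vee$ is a lattice and $R$ is a finite group of diagram automorphisms.

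The extended affine Hecke algebra $\cH(W_e)$ has the Bernstein basis $\theta_xT_rT_w$, with $x\in\mathbb X$, $r\in R$ and $w\in W_f$. The relations
\[
 \theta_xT_{s_\alpha}-T_{s_\alpha}\theta_{s_\alpha x}=f_\alpha\,(\theta_x-\theta_{s_\alpha x})
\]
hold, with $Y_\alpha$ read as $\theta_{Y_\alpha}$; see \cite[\S3]{Lus} and \cite{Vig3}. Induce the character $T_s\mapsto v_s$, $T_r\mapsto1$ from the finite subalgebra. The resulting action on $k[\mathbb X]$ defines a homomorphism
\[
 \iota:\cH(W_e)\longrightarrow k(Q^\vee)\otimes_{k[Q^\vee]}k[W_e],
\]
with $\theta_x\mapsto x$, $T_r\mapsto r$ and $T_{s_\alpha}\mapsto f_\alpha+c_\alpha s_\alpha$. It is injective because the $c_\alpha$ are nonzero. It respects the gradings by $\Omega_e=W_e/W_a$.

Grade $k[\hat\Omega]$ by $\Omega_e$ through the action of $\Omega$ on $\mathfrak A'$. Then $\cH(W_a,\mathbf q)\rtimes k[\hat\Omega]$ is the subalgebra of $\cH(W_e)\otimes k[\hat\Omega]$ spanned by the tensors whose two factors have the same degree. The algebra $k[\hat W]$ sits inside $k[W_e]\otimes k[\hat\Omega]$ in the same way. Hence $\iota\otimes1$ embeds $\cH(W_a,\mathbf q)\rtimes k[\hat\Omega]$ in $k(Q^\vee)\otimes_{k[Q^\vee]}k[\hat W]\subseteq\mathcal A$. The pairs $(xr,\omega)$ of equal degree are the elements $\gamma\in\hat\Gamma$, and $\theta_xT_rT_w\otimes\omega$ maps to $\gamma T_w$.
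\end{proof}

\subsection{Proof of Theorem~\ref{thm:algebra}}
Normalize the intertwining operators by
\[
 R_{Q'|Q}=\prod_{\alpha\in\Phi(Q')\setminus\Phi(Q)}c_\alpha^{-1}\cdot J_{Q'|Q}.
\]
By \eqref{eq:c}, $R_{Q|Q'}R_{Q'|Q}=1$ for adjacent chambers. With (J2), induction on the length of a gallery gives $R_{Q''|Q'}R_{Q'|Q}=R_{Q''|Q}$ for all triples. These operators also satisfy \eqref{eq:equivariance}. Hence $\hat w\mapsto R_{P|wP}\lambda(\hat w)$ defines an action of $\mathcal A$ on $\Pi_\KK$. We show that it identifies $\cH'$ with $\cH_\fs$.

\emph{The algebra $\cH'$ acts integrally.} If no wall of $\Phi_a$ separates $Q$ from $P$, then $R_{P|Q}$ and its inverse are integral. This applies to $Q=\gamma P$ with $\gamma\in\Gamma$, so $\hat\Gamma$ acts integrally. For a simple root $\alpha$ of $\Phi_a^+$, choose such a $Q$ with $\ker\alpha$ as a wall. Then
\[
 R_{Q|P}\,T_{s_\alpha}R_{P|Q}=f_\alpha+J_{Q|s_\alpha Q}\lambda(s_\alpha),
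\]
which is integral by Proposition~\ref{prop:rankone}.

\emph{Leading terms.} Choose a lift $\hat u\in\hat W$ of each $u\in W$, and put $J_{\hat u}=J_{P|uP}\lambda(\hat u)$. Let $d(u)$ be the number of walls separating $P$ from $uP$, where $\ker\alpha$ is counted with weight $\dim N_\alpha$. Then $d(u)=\dim Pu^{-1}P-\dim P$.

Let $h=\sum_ub_uJ_{\hat u}$ with $b_u\in D$, and let $u$ have maximal $d(u)$ among the elements with $b_u\ne0$. We claim that
\begin{equation}\label{eq:leading}
 \text{for each $x\in\Sigma$ there is $\phi\in\Pi$ with }(h\phi)(1)=b_ux .
\end{equation}
By \eqref{eq:integral}, the functional $\phi\mapsto(J_{\hat u'}\phi)(1)$ is supported on the closure of $Pu'^{-1}P$. If $u'\ne u$ and $b_{u'}\ne0$, this closure does not contain $Pu^{-1}$, by dimension. Take $\phi$ supported in a small neighborhood of $Pu^{-1}$. Only $u$ then contributes, through the integral \eqref{eq:integral}, and this integral can be given any value in $\Sigma$. This proves \eqref{eq:leading}.

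In particular, the $J_{\hat u}$ are linearly independent over $D$. On the other hand, $\Hom_M({}^w\Sigma,\Sigma_\KK)$ has dimension $1$ over $D$ if $w\in W$, and is zero otherwise. Frobenius reciprocity and the geometric lemma now give
\[
 \Hom_G(\Pi,\Pi_\KK)=\bigoplus_{u\in W}DJ_{\hat u}=\mathcal A .
\]
Thus $\cH'\subseteq\cH_\fs\subseteq\mathcal A$.

\emph{Equality.} Let $\gamma\in\hat\Gamma$ and $w\in W_f$. Expanding $T_w$ along a reduced word gives
\[
 \gamma T_w\in J_{\gamma w}+\sum_{w'<w}DJ_{\gamma w'} .
\]
We have $d(\gamma w')<d(\gamma w)$ for $w'<w$. It suffices to check this when $w'=s_\beta w$ with $\beta\in\Phi_a$. The wall $\ker\gamma\beta$ then separates $P$ from $\gamma wP$. Reflecting the part of a minimal gallery beyond this wall gives a gallery of smaller weight from $P$ to $\gamma w'P$.

So the $\gamma T_w$, with $\gamma$ running over representatives of $\hat\Gamma/\hat\Lambda$, form a $D$-basis of $\mathcal A$. They form a $B$-basis of $\cH'$. Write $h\in\cH_\fs$ in this basis, and subtract the terms whose coefficients lie in $B$. If any term remains, choose one with $d(\gamma w)$ maximal. By \eqref{eq:leading}, its coefficient preserves $\Sigma$ and so lies in $B$, a contradiction. Hence $\cH_\fs=\cH'$, and Lemma~\ref{lem:bernstein} completes the proof. \qed

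\section{Classification of irreducible representations}

\subsection{The bijection}
Recall that $\cC_\fs$ consists of the subquotients of direct sums of copies of $\Pi$, and that $\cF=\Hom_G(\Pi,-)$. Write $\cH=\cH_\fs$.

\begin{theorem}\label{thm:classification}
The functor $\cF$ is exact on $\cC_\fs$. An irreducible representation $\pi$ lies in $\Irr(G)_\fs$ if and only if $\cF\pi\ne0$. The map $\pi\mapsto\cF\pi$ is a bijection from $\Irr(G)_\fs$ to the set of isomorphism classes of simple right $\cH$-modules. For $V\in\cC_\fs$ of finite length and $\pi\in\Irr(G)_\fs$, we have $[V:\pi]=[\cF V:\cF\pi]$.
\end{theorem}

\begin{proof}
Let $Q\in\cP(M)$. Since $\Pi\cong\Pi_{\bar Q}$, second adjointness gives
\begin{equation}\label{eq:F}
 \cF V\cong\Hom_{M^0}(\sigma_0,r_QV).
\end{equation}
For $V\in\cC_\fs$, the representation $r_QV$ is semisimple over $M^0$, by Proposition~\ref{prop:semisimple}. So $\cF$ is exact on $\cC_\fs$ and commutes with direct sums. Taking a presentation, we obtain $\cF(N\otimes_\cH\Pi)=N$ for every right $\cH$-module $N$.

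Suppose that $\pi\subseteq i_Q(\sigma\otimes\chi)$. As $\sigma\otimes\chi$ is a quotient of $\Sigma$, we have $\pi\in\cC_\fs$. Moreover, $r_Q\pi$ maps onto $\sigma\otimes\chi$, so $\cF\pi\ne0$ by semisimplicity and \eqref{eq:F}.

Conversely, suppose that $\cF\pi\ne0$. Then $\pi$ is a quotient of $\Pi$. The isotypic components of the $M$-conjugates of $\sigma_0$ form a nonzero direct summand of the finitely generated representation $r_P\pi$. An irreducible quotient of this summand is some $\sigma\otimes\chi$, and $\pi$ embeds in $i_P(\sigma\otimes\chi)$.

The rest is the usual argument for quasi-projective objects. If $\pi\in\Irr(G)_\fs$, each nonzero map $\Pi\to\pi$ is onto. By exactness, it generates $\cF\pi$. So $\cF\pi$ is simple, and $\pi$ is a quotient of $\cF\pi\otimes_\cH\Pi$. Now let $N$ be any simple module, and put $V=N\otimes_\cH\Pi$. Since $V$ is generated by the images of the elements of $\cF V=N$, the functor $\cF$ kills every proper subrepresentation. The sum of these is again killed by $\cF$. Hence $V$ has a unique irreducible quotient $\pi$, and $\cF\pi=N$. This proves the bijection. The equality of multiplicities follows from exactness.
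\end{proof}

\subsection{Semisimple parahoric subalgebras}

\begin{theorem}\label{thm:closed}
Suppose that $\Omega$ has no element of order $\ell$. Suppose also that $\cH(W_I)$ is semisimple for every set $I$ of simple reflections of $W_a$ that generates a finite group. Then $\cF$ is an equivalence from $\cC_\fs$ to the category of right $\cH$-modules. In particular, every irreducible object of $\cC_\fs$ lies in $\Irr(G)_\fs$.
\end{theorem}

\begin{proof}
Let $N$ be a right $\cH$-module.

\emph{Step 1: $N$ has projective dimension at most $\dim\mathfrak A$.} We use the resolution of \cite{OS}. Triangulate the closed alcove $\mathfrak c$ in an $\Omega$-invariant way, so that its faces are subcomplexes and each simplex $c$ is fixed pointwise by its finite stabilizer $\Omega_c$. Let $I(c)$ be the set of simple reflections fixing $c$. Form the chain complex
\[
 C_i=\bigoplus_{\dim c=i}N\otimes_{\cH(W_{I(c)})}\cH(W_a,\mathbf q).
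\]
Filter it by the length of $w$ in the tensors $x\otimes T_w$. The graded piece for $w\in W_a$ is the chain complex, with coefficients in $N$, of $\mathfrak c$ relative to the union of the faces fixed by the left descents of $w$. For $w\ne1$, these convex faces have a common point, so the piece is acyclic. Thus $C_\bullet$ resolves $N$.

The diagonal action of $\hat\Omega$ makes $C_\bullet$ a complex of $\cH$-modules. Each $C_i$ is a direct sum of modules induced from the algebras $\cH(W_{I(c)})\rtimes k[\hat\Omega_c]$. These algebras are semisimple by the hypotheses and Maschke's theorem. So $C_i$ is projective.

\emph{Step 2: $N$ embeds in a module induced from $B$.} Put $V=N\otimes_\cH\Pi$. Let $\tau$ be the direct summand of $r_PV$ on which $M^0$ acts through $M$-conjugates of $\sigma_0$. By Clifford theory, $\tau=N'\otimes_B\Sigma$ with $N'=\Hom_M(\Sigma,\tau)$. The projection onto $\tau$ gives a map $V\to i_P\tau=N'\otimes_B\Pi$. By \eqref{eq:F}, $\cF$ kills its kernel. Applying $\cF$ gives an embedding $N\to N'\otimes_B\cH$.

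\emph{Step 3: $\Pi$ is flat over $\cH$.} Both $\cH$ and $\Pi$ are flat left $B$-modules. So $\Tor_i^\cH(N'\otimes_B\cH,\Pi)=0$ for $i\ge1$. By Step 2, $\Tor_i^\cH(N,\Pi)\cong\Tor_{i+1}^\cH(N_1,\Pi)$ for some module $N_1$. Iterating and using Step 1, we get $\Tor_1^\cH(N,\Pi)=0$.

\emph{Step 4.} By flatness, $V=N\otimes_\cH\Pi$ embeds in $i_P\tau$. A nonzero subrepresentation $V'\subseteq V$ therefore has a nonzero map $r_PV'\to\tau$, and $\cF V'\ne0$ by \eqref{eq:F}. Now let $V'\subseteq V$ be arbitrary. The quotient $V'/(\cF V'\otimes_\cH\Pi)$ is killed by $\cF$ and embeds in $(N/\cF V')\otimes_\cH\Pi$. By what we have just shown, it is zero. Hence the essential image of $-\otimes_\cH\Pi$ is closed under subquotients. It is therefore all of $\cC_\fs$, and $\cF$ is a quasi-inverse.
\end{proof}

\section{The case \texorpdfstring{$q\equiv1\pmod\ell$}{q=1 mod l}}

The proof in this section is a fixed-point argument, in the spirit of the Smith theory of Treumann and Venkatesh \cite{TV}.

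\begin{theorem}\label{thm:q1}
If $q\equiv1\pmod\ell$, then no reflection is relevant. Hence $\cH_\fs\cong k[\hat W]$.
\end{theorem}

\begin{proof}
We work in $L=L_\alpha$, with $P=P_\alpha=MN$ and $\bar N=N_{-\alpha}$. Let $\hat s=(n,\eta)$ lift an $\alpha$-reflection, and put $J=J_+\lambda(\hat s)$. For an open compact subgroup $\bar U\subset\bar N$ and $x\in\Sigma$, let $\phi_{\bar U,x}\in\Pi_+$ be supported on $P\bar U$, with value $x$ on $\bar U$. We will show that $(J\phi_{\bar U,x})(1)=0$ for some $\bar U$ and all $x$. Since $J+f$ is integral, this gives $f\Sigma\subseteq\Sigma$, and hence $\epsilon=\epsilon'=0$.

Let $y\in X_*(A_M)$ be a primitive cocharacter inverted by $n$. Put $a=y(\varpi)$, and let $b\in B$ be its action on $\Sigma$. For $\phi=\phi_{\bar U,x}$, put
\[
 \psi=\delta_P(a)^{-1/2}a\phi-b\phi=\phi_{a\bar Ua^{-1},bx}-\phi_{\bar U,bx}.
\]
Then $(J\psi)(1)=(b-b^{-1})(J\phi)(1)$, so it suffices to show that $(J\psi)(1)=0$.

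Since $\psi(1)=0$, the image of $\lambda(\hat s)\psi$ in $r_P\Pi_-$ comes from the open cell. Its average over a large open compact subgroup of $N$ is therefore supported on that cell. Consequently, for all large open compact subgroups $U\subset N$, the value $(J\psi)(1)$ is a multiple of $a_{\hat s}\int_U\psi(n^{-1}u)\,du$.

Let $\zeta$ be a root of unity of order $\ell$ if $\ell$ is odd, and of order $4$ if $\ell=2$. Then $\zeta\in F$ when $\ell$ is odd. Put $z=y(\zeta)$. Choose $U$ and $\bar U$ to be the groups of $F$-rational points in $z$-stable open compact subgroups over $F(\zeta)$. Conjugation by $a$ preserves this property, so $U$ can be arbitrarily large. It remains to prove, for such groups, that
\[
 \int_Ug(u)\,du=0,\qquad g(u)=\phi_{\bar U,x}(n^{-1}u).
\]

If $g(u)\ne0$, then $n^{-1}u=u'm\bar u$ for unique $u'\in N$, $m\in M$ and $\bar u\in\bar U$. For any geometric point $z'$ of the image of $y$,
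\begin{equation}\label{eq:smith}
 n^{-1}(z'uz'^{-1})=(z'^{-1}u'z')\,(z'^{-2}m)\,(z'\bar uz'^{-1}).
\end{equation}
Since $z^2\ne1$, the element $z$ does not fix $u$. The element $z^2$ is central in $M$ and has order $\ell$, so it acts trivially on $\Sigma$. If $\ell$ is odd, then $g$ is invariant under $z$, and $z$ acts freely on its support. Hence the integral vanishes in $k$.

Let $\ell=2$. By \eqref{eq:smith}, $g$ is invariant under the involution $z^2=y(-1)$. Choose a $z^2$-stable open normal subgroup $U'\subseteq U$ such that $g$ is constant on its cosets. Only the fixed cosets contribute modulo $2$. Since $U$ is pro-$p$ and $p$ is odd, they form the group $U^{z^2}/U'^{z^2}$. So our integral is a multiple of $\int_{U^{z^2}}g$. On $U^{z^2}$, conjugation by $z$ is an $F$-rational involution. If $z^2$ fixes $u$, it also fixes $u'$ and $\bar u$, by \eqref{eq:smith}. The same formula then shows that $z$ preserves $g$ on $U^{z^2}$. It acts freely on the support, so this integral vanishes too.
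\end{proof}

\begin{corollary}\label{cor:q1}
Suppose that $q\equiv1\pmod\ell$.
\begin{enumerate}
\item The set $\Irr(G)$ is in bijection with the set of $G$-conjugacy classes of triples $(M,\sigma,\rho)$. Here $\sigma$ is an irreducible cuspidal representation of $M$, and $\rho$ is a simple module of a certain twisted group algebra of the stabilizer $W(M)_\sigma$.
\item If $\ell\nmid|W_0|$, then every irreducible cuspidal representation of $G$ is supercuspidal. Moreover, all irreducible subquotients of $i_P\sigma$ have cuspidal support $(M,\sigma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The algebra $k[\hat W]$ is a crossed product of $B$ with $W$. The simple right $B$-modules are the spaces $\Hom_M(\Sigma,\sigma')$, where $\sigma'$ runs over the unramified twists of $\sigma$. So (1) follows from Theorem~\ref{thm:classification} and Clifford theory.

The finite subgroups of $\Omega=\Wt$ embed in $W(M)$, which is a subquotient of $W_0$. In (2), Theorem~\ref{thm:closed} therefore applies to every series. Each irreducible subquotient of $i_P\sigma$ then has a nonzero Jacquet module along $P$. The constituents of that module are conjugates of $\sigma$, which gives the second assertion. Finally, an irreducible subquotient of a representation properly induced from an irreducible one is a subquotient of some $i_P\sigma$ with $P\ne G$. So it is not cuspidal.
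\end{proof}

\section{Examples}

For an unramified character of a split torus, the rank-one $j$-function is a constant times
\[
 g(x)=\frac{(1-qx)(1-q^{-1}x)}{(1-x)^2},
\]
where $x$ is the value of the character on $\alpha^\vee(\varpi)$.

\subsection{The unramified series of \texorpdfstring{$\mathrm{GL}_2$}{GL2}}
Let $M$ be the diagonal torus and $\sigma$ the trivial character. Then $\Wt=\ZZ^2\rtimes S_2$. Comparing $g(X)$ with \eqref{eq:j} gives $\epsilon^2=\epsilon'^2=q-2+q^{-1}$. So $\cH_\fs$ is the usual affine Hecke algebra with parameter $q$.

If $\ell\mid q+1$, the space of locally constant functions on $\mathbb P^1(F)$ has a cuspidal constituent, which $\cF$ kills. For odd $\ell$, the rank-one parahoric subalgebras are not semisimple. For $\ell=2$, we have $W_a=1$, and $\Omega=\Wt$ has elements of order $2$. Thus neither hypothesis of Theorem~\ref{thm:closed} can be omitted.

\subsection{A series of \texorpdfstring{$\mathrm{Sp}_4$}{Sp4} with non-supercuspidal support}
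Let $G=\mathrm{Sp}_4(F)$ and $M=\mathrm{GL}_2(F)$, and let $\ell$ be an odd divisor of $q+1$. Take for $\sigma$ the cuspidal constituent of the reduction of the Steinberg representation $\tau$ of $M$. With $\xi=\operatorname{val}\circ\det$, (H1) gives, up to a constant,
\[
 j_\tau(t)=g(q^{1/2}t)\,g(q^{-1/2}t)\,g(t^2)
 =\frac{(1-q^{3/2}t)(1-q^{-3/2}t)}{(1-q^{1/2}t)(1-q^{-1/2}t)}\,g(t^2).
\]
Modulo $\ell$, the first factor is $1$. So $j_\sigma$ is a constant times $(1+t^2)^2/(1-t^2)^2$.

The restriction $\sigma|_{M^0}$ is the sum of two nonisomorphic irreducible representations. Hence $\Lambda$ has index $2$ in $M/M^0$, and $X$ corresponds to $t^{\pm2}$ up to sign. Formula \eqref{eq:j} gives $\epsilon^2=\epsilon'^2=-4$. Therefore $\Omega=1$, and $\cH_\fs$ is the Hecke algebra of type $\widetilde A_1$ with parameters $(-1,-1)$.

This algebra has three conjugacy classes of elements of finite order in its Weyl group. The naive kernel of \cite[Theorem~3.2]{He} is spanned by the classes of $T_{s_0}+1$ and $T_{s_1}+1$, in the original normalization of the generators. By \cite[Proposition~3.3]{He}, the rigid quotient of its Grothendieck group has dimension $3-2=1$. Indeed, its simple modules are one character and the irreducible two-dimensional principal series. By Theorem~\ref{thm:classification}, these classify the irreducible representations of $\mathrm{Sp}_4(F)$ in the series of $\sigma$.

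\end{document}
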